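\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{set}[theo]{Setting}
\newtheorem{ex}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nklt}{\operatorname{Nklt}}
\newcommand{\Nlc}{\operatorname{Nlc}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\sO}{\mathcal O}
\newcommand{\J}{\mathcal J}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline\partial}
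\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\begin{document}

\title[Almost nonnegative Ricci curvature]
{Rationally connected manifolds with almost nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a rationally connected manifold of dimension $n$ has nef anti-canonical bundle as soon as it carries one K\"ahler metric with $\Ric\cdot\diam^2\geq-\varepsilon(n)$. No lower bound for the volume and no other curvature bound is assumed. The Betti numbers of such manifolds are bounded in terms of $n$. We deduce this from a gap theorem for klt pairs $(X,\Delta)$ with $X$ smooth and rationally connected: if $-(K_X+\Delta)+\alpha$ is nef for an ample class $\alpha$ whose Lelong numbers lie below a constant depending only on the dimension and the index, then $-(K_X+\Delta)$ is nef.
\end{abstract}

\maketitle
\tableofcontents

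\section{Introduction}

A compact K\"ahler manifold has nef anti-canonical bundle exactly when a fixed K\"ahler class contains, for every $\varepsilon>0$, a metric $\omega$ with $\Ric(\omega)\geq-\varepsilon\omega$ (see \cite{DPS93}). Such a manifold is a locally constant family of rationally connected manifolds over a base with $c_1=0$. This was proved by Cao--H\"oring \cite{CH19} for projective manifolds, by Campana--Cao--Matsumura \cite{CCM} and Matsumura--Wang \cite{MW} for projective klt pairs (after a quasi-\'etale cover in the singular case), and in \cite{MWWZ} for K\"ahler manifolds. These theorems reduce the classification to the rationally connected case, which is the subject of this paper.

We prove two results. The first says that, in this case, Gromov's condition of almost nonnegative Ricci curvature implies nefness (Theorem \ref{thm-ricci}). The second is an algebraic gap theorem for pairs, from which the first is derived (Theorem \ref{thm-pair}).

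\subsection{A gap theorem for the Ricci curvature}

Nefness involves infinitely many metrics in one class. Gromov's condition involves one metric, normalized by its diameter, and gives no control of its class.

\begin{prob}\label{prob}
Let $(X,\omega)$ be a compact K\"ahler manifold with $\Ric(\omega)\geq-\varepsilon\,\diam(X,\omega)^{-2}\,\omega$, where $\varepsilon$ is small in terms of the dimension. Is $-K_X$ nef?
\end{prob}

We give an affirmative answer for rationally connected manifolds of every dimension.

\begin{theo}\label{thm-ricci}
For every $n$ there are constants $\varepsilon(n)>0$ and $b(n)$ with the following property. Let $X$ be a rationally connected projective manifold of dimension $n$ with a K\"ahler metric $\omega$ such that
$$
\Ric(\omega)\geq-\frac{\varepsilon(n)}{\diam(X,\omega)^{2}}\,\omega .
$$
Then $-K_X$ is nef, and the Betti numbers of $X$ are at most $b(n)$.

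In particular, every K\"ahler class of $X$ contains, for every $\varepsilon>0$, a metric $\omega_\varepsilon$ with $\Ric(\omega_\varepsilon)\geq-\varepsilon\omega_\varepsilon$.
\end{theo}

Thus a single curve $\gamma$ with $K_X\cdot\gamma>0$, of whatever degree, forces a definite amount of negative Ricci curvature on every K\"ahler metric. The metrics are allowed to collapse. By comparison, Lee--Tam \cite{LeeTam} work with noncollapsed metrics and lower bounds on curvatures stronger than the Ricci curvature.

The bound on Betti numbers has no Riemannian analogue: the blow-up of $\mathbb P^2$ at any number of points has a Riemannian metric of positive Ricci curvature \cite{SY93}. Moreover ``nef'' cannot be improved to ``hermitian semi-positive'' (see Example \ref{ex}). We do not solve Problem \ref{prob} for arbitrary $X$; see Remark \ref{rem-general}.

\subsection{A gap theorem for klt pairs}

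For a pseudo-effective class $\alpha$ on a compact K\"ahler manifold, let $\lambda(\alpha)$ be the supremum of the Lelong numbers, at all points, of all closed positive currents in $\alpha$. We normalize so that the Lelong numbers of a divisor are its multiplicities.

\begin{theo}\label{thm-pair}
For all $n,r\in\mathbb Z_+$ there is $\lambda_0(n,r)>0$ with the following property. Let $(X,\Delta)$ be a klt pair such that $X$ is a rationally connected projective manifold of dimension $n$ and $r\Delta$ is integral. If $-(K_X+\Delta)+\alpha$ is nef for some ample class $\alpha$ with $\lambda(\alpha)\leq\lambda_0(n,r)$, then $-(K_X+\Delta)$ is nef.
\end{theo}

The converse is obvious, so this characterizes nefness. Note that $\alpha$ need not be small in any norm, even for fixed $X$, because $\lambda$ is invariant under automorphisms.

\subsection{Method and earlier work}

Consider a sequence of pairs as in Theorem \ref{thm-pair} with $\lambda(\alpha)\to0$. We first construct bounded small modifications on which $\alpha$ tends to zero. This uses towers of Fano type fibrations, as do Di Cerbo--Svaldi \cite{DS21} and Birkar \cite{Bir23}. Birkar proved boundedness in codimension one when the anti-canonical divisor is already nef; for Calabi--Yau pairs see also F.~Xu \cite{Xu26}.

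The small modifications may involve unboundedly many flips, so they do not detect nefness. We therefore show that $K_X+\Delta$ descends to a bounded birational model. For nef divisors such a descent theorem is due to Birkar \cite{Bir21b}, and we extend it to integral divisors that are only almost nef. Finally, an induction on lc centers transfers nefness from the generic member of a bounded family to the given members.

We use one result from 2026: the existence of minimal models for generalized pairs, proved in the preprint \cite{Ope26} and stated as Theorem \ref{thm-mm}. It enters once, in Subsection \ref{sub-pair}. The pair to which it is applied has a weak Zariski decomposition. By \cite{LT22}, minimal models of smooth varieties of dimension $n-1$ would therefore suffice, and \cite{Ope26} is not needed for $n\leq5$.

\smallskip

Section \ref{Sec2} sets up a language for bounded sequences and states the results that we quote. Section \ref{Sec3} treats Lelong numbers. Section \ref{Sec4} constructs the bounded small modifications, and Section \ref{Sec5} proves the descent theorem. Both main theorems are proved in Section \ref{Sec6}.

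\section{Preliminaries}\label{Sec2}

Varieties are projective, and divisors are $\Q$-divisors unless they are called integral or Cartier. We write $\xi\preceq\eta$ if $\eta-\xi$ is pseudo-effective. The log discrepancy of a divisorial valuation $v$ is denoted by $A_{Z,B}(v)$, or by $A_Z(v)$ if $B=0$. A pair is \emph{$\delta$-lc} if all its log discrepancies are at least $\delta$.

Let $M$ be a $\Q$-Cartier divisor. Its \emph{trace} $M_V$ on a birational model $V$ is obtained by pulling back to a common resolution and pushing forward. A \emph{general member} of a semi-ample divisor $M$ is $1/k$ times a general element of $|kM|$, with $k$ large and divisible.

\subsection{Bounded sequences}

Fix a non-principal ultrafilter on $\mathbb Z_+$. Limits and the words ``almost all $i$'' refer to it. The ultrapower $\KK$ of $\mathbb C$ is a field isomorphic to $\mathbb C$.

A variety $Y$ over $\KK$ is defined by finitely many equations, so it gives complex varieties $Y_i$ for almost all $i$. Concretely, $Y$ comes from the generic fiber of a family over a complex variety $T$. The $Y_i$ are the fibers over points $t_i$, almost all of which lie in any given dense Zariski open subset of $T$. Conversely, every sequence of subvarieties of bounded degree in a fixed projective space arises in this way.

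We call such sequences \emph{bounded} and identify them with objects over $\KK$. We do the same for morphisms, ideal sheaves and divisors. In particular the coefficients of a bounded divisor do not depend on $i$. A constructible property, such as smoothness, ampleness or the value of $h^0$, holds over $\KK$ if and only if it holds for almost all $i$. We do \emph{not} assume this for nefness.

When dealing with sequences we usually omit the index $i$. Assertions then refer to almost all $i$, unless we say ``over $\KK$''. Positive constants such as $C$ and $\delta$ are independent of $i$. A bounded variety $Y$ comes with a bounded very ample divisor $H$, and $\deg D:=D\cdot H^{\dim Y-1}$.

\begin{lemm}\label{lem-bdd}
Let $Y$ be a bounded normal variety.
\begin{enumerate}
\item Let $D$ be any sequence of effective divisors. Then $(\deg D)H-D$ is $\Q$-linearly equivalent to an effective divisor. If $D$ is $\Q$-Cartier, then $C(\deg D)H\pm D$ are nef. If $Y$ is smooth, then $D\cdot\gamma\geq-C\mult_\gamma(D)\,H\cdot\gamma$ for every curve $\gamma$.
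\item Let $B$ be a sequence of effective divisors such that $CH-(K_Y+B)$ is ample. Then the multiplier ideal $\J(Y,B)$ and every lc center of $(Y,B)$ are bounded.
\item Let $L$ be a $\Q$-Cartier divisor over $\KK$. It is nef over $\KK$ if and only if $L+o(1)H$ is nef on $Y_i$. If $L+o(1)H$ is pseudo-effective on $Y_i$, then so is $L$.
\item If $Y_i$ has rational singularities, a bounded divisor that is $\Q$-Cartier on $Y_i$ is $\Q$-Cartier over $\KK$. In particular its Cartier index is bounded.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) A prime divisor of degree $e$ lies on a hypersurface of degree $e$ not containing $Y$. This gives the first assertion.

Let $Y$ be smooth and let $D$ be integral, of multiplicity $\mu$ along $\gamma$. The leading term of its equation is a non-zero map $\sO(-D)|_\gamma\to\operatorname{Sym}^\mu\Omega_Y|_\gamma$. As $T_Y(CH)$ is globally generated, the third assertion follows. Since $\mu\leq\deg D$, applying it to $D$ and to $(\deg D)H-D$ gives the second assertion for smooth $Y$.

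In general take a bounded resolution $\pi:Y'\to Y$, polarized by $H'$. Then $\deg\pi^*D\leq C\deg D$. So it suffices to show that every curve in $Y$ is the image of a curve $\gamma'$ with $H'\cdot\gamma'\leq C\pi^*H\cdot\gamma'$. Given a bounded subvariety $S\subset Y$, choose a bounded $S'\subset Y'$ that is generically finite over $S$. On $S'$ the class $C\pi^*H-H'$ is effective for some $C$. This settles all curves in $S$ outside a bounded proper closed subset, and we conclude by Noetherian induction.

(2) If $W$ is an lc center, a suitable ideal of $W\cup\Nlc(Y,B)$ has no higher cohomology after twisting by $kH$, $k\geq C$ (see \cite[Theorem 11.1]{Fuj11}). The same holds for $\J(Y,B)$ by Nadel vanishing. By Castelnuovo--Mumford regularity these ideals are generated in bounded degree.

(3) The first assertion follows from the constructibility of ampleness. For the second, work on a bounded resolution. By Nadel vanishing there is a bounded ample divisor $G$ such that $h^0(F+G)\neq0$ for every Cartier divisor $F$ with $F+H$ pseudo-effective. Hence $h^0(mL+G)\neq0$ over $\KK$ for each divisible $m$. By semi-continuity this holds on all fibers over a dense open subset of $T$ that is independent of $m$.

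(4) By \cite[12.1.4]{KM92}, the divisor is $\Q$-Cartier if and only if its strict transform on a resolution becomes numerically trivial over $Y$ after adding an exceptional divisor. Over $\KK$ this is a finite system of linear equations with rational coefficients. It is solvable because it is solvable on $Y_i$.
\end{proof}

\subsection{Results from birational geometry}

We use \cite{BCHM} and the negativity lemma freely. In the above language, the theorems of Birkar that we need read as follows. Dimensions are fixed.

\begin{theo}\label{thm-birkar}
\leavevmode
\begin{enumerate}
\item \textup{(\cite[Theorem 1.8]{Bir21a})} Let $Y$ be bounded and let $(Y,B)$ be $\delta$-lc with $\deg B\leq C$. There is a constant $t>0$ such that $(Y,B+D)$ is $\delta/2$-lc for all effective $\Q$-Cartier $D$ with $\deg D\leq t$. In particular $v(D)\leq t^{-1}(\deg D)A_{Y,B}(v)$ for all effective $\Q$-Cartier $D$ and all $v$.
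\item \textup{(\cite[Theorem 1.1]{Bir23})} Let $f:Z\to S$ be a contraction and let $(Z,B)$ be a $\delta$-lc pair such that $K_Z+B\sim_\Q f^*L$ and $B$ is big over $S$. Then the generalized pair on $S$ given by the canonical bundle formula is $\delta_1$-lc for a constant $\delta_1>0$.
\item \textup{(\cite{Bir24}; see \cite[Theorem 2.4]{Xu26} for this form)} If, in \textup{(2)}, $S$ is bounded and $CH-L$ is ample, then $f:Z\to S$ is bounded.
\item \textup{(\cite[Theorem 1.8]{Bir19})} Let $E$ be the exceptional divisor of a plt blow-up of a klt singularity $y\in V$. Then $E$ is an lc place of an lc pair $(V,\Lambda)$ with $l(K_V+\Lambda)\sim0$ near $y$, where $l$ depends only on $\dim V$.
\end{enumerate}
\end{theo}

\begin{theo}[{\cite[Theorem 1.6]{BZ16}}]\label{thm-acc}
Consider generalized lc pairs $(E,B+tQ)$ of fixed dimension with $K_E+B+tQ\equiv0$, where $Q$ is a nef Cartier divisor on a birational model. Assume that $t$ and the coefficients of $B$ lie in a fixed set satisfying the descending chain condition. Then the coefficients of $B$ lie in a fixed finite set, and so does $t$ if $Q\not\equiv0$.
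\end{theo}

\begin{theo}[\cite{Ope26}]\label{thm-mm}
Let $(V,B+Q)$ be a $\Q$-factorial generalized klt pair over an algebraically closed field of characteristic zero, where $B$ is a $\Q$-divisor and $Q$ is a nef $\Q$-Cartier divisor on a birational model. If $K_V+B+Q_V$ is pseudo-effective, then the pair has a minimal model.
\end{theo}

\section{Classes with small Lelong numbers}\label{Sec3}

\subsection{Lelong numbers under a Ricci lower bound}

The next proposition is the only place where the metric is used. Its proof rests on the subharmonicity of the logarithm of the volume form along geodesics of K\"ahler potentials, an idea familiar from the convexity of the K-energy (see \cite{BB17}).

\begin{prop}\label{prop-lelong}
There are constants $\kappa(n)>0$ and $C(n)$ such that every compact K\"ahler manifold $(X,\omega)$ of dimension $n$ with $\diam\leq1$ and $\Ric(\omega)\geq-\kappa(n)\omega$ satisfies $\lambda([\omega]/2\pi)\leq C(n)$.
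\end{prop}

\begin{proof}
Let $\Ric(\omega)\geq-\kappa\omega$ with $\kappa\leq1$. All integrals are divided by $\int_X\omega^n$. Put $\omega_\psi:=\omega+\ddbar\psi$ and $\Delta_\omega:=\tr_\omega\ddbar$. The lower bound for the Green function \cite[Theorem 3.2]{BM87} gives $C_0=C_0(n)$ such that, for every constant $b\geq0$,
\begin{equation}\label{eq-green}
\Delta_\omega u\leq b\quad\Longrightarrow\quad\inf u\geq\int u\,\omega^n-C_0b .
\end{equation}

\step{Step 1: an oscillation bound.}
Let $\psi$ be smooth with $\omega_\psi>0$, $\omega_\psi^n\leq\Lambda\omega^n$, $\sup\psi=0$ and $\inf\psi=-T$. We claim that
\begin{equation}\label{eq-osc}
T\leq2(n+1)C_0(2+\log\Lambda)\qquad\text{if }2(n+1)C_0\kappa\leq1 .
\end{equation}

Let $\tau$ be the coordinate on $\{0\leq\operatorname{Re}\tau\leq1\}/\sqrt{-1}\mathbb Z$, and put $t:=\operatorname{Re}\tau$. By Chen \cite{Che00}, for $0<\eta\leq1$ there is a smooth function $\Phi=\Phi_t(x)$, bounded independently of $\eta$, with $\Phi_0=0$, $\Phi_1=\psi$ and
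$$
\Omega:=\omega+\ddbar\Phi>0,\qquad
\Omega^{n+1}=(n+1)\eta\,\omega^n\wedge\sqrt{-1}\,d\tau\wedge d\bar\tau .
$$
Put $f:=\omega_{\Phi_t}^n/\omega^n$. Then $|d\tau|^2_\Omega=f/\eta$ and $\Ric(\Omega)=\Ric(\omega)$. The Bochner formula for the holomorphic form $d\tau$ gives
$$
\Delta_\Omega\log f\geq-\kappa\tr_\Omega\omega=-\kappa(n+1)+\kappa\Delta_\Omega\Phi .
$$
Set $b:=\log\Lambda+\kappa T+1$ and $h:=\log f-\kappa\Phi+t^2-bt$. Then $h=0$ for $t=0$, $h\leq0$ for $t=1$, and
$$
\Delta_\Omega h\geq-(n+1)+f/(2\eta).
$$
At a positive maximum of $h$ we would have both $f\leq2(n+1)\eta$ and $\log f\geq\kappa\Phi-1$. This is impossible for small $\eta$, so $h\leq0$.

Let $u:=\partial_t\Phi|_{t=0}$. Since $\Phi$ is convex in $t$, we have $u\leq\psi\leq0$. Differentiating $h$ at $t=0$ now gives $\Delta_\omega u\leq b+\kappa u\leq b$.

The energy $\mathcal E(\phi)=\frac1{n+1}\sum_{j=0}^n\int\phi\,\omega_\phi^j\wedge\omega^{n-j}$ satisfies $\partial_t^2\mathcal E(\Phi_t)=4\eta$. Hence $\int u\,\omega^n=\mathcal E(\psi)-2\eta$. By \eqref{eq-green} we have $\int\psi\,\omega^n\geq-nC_0$, so $\mathcal E(\psi)\geq-C_0-\frac n{n+1}T$. Therefore
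$$
-T\geq\inf u\geq-C_0-\tfrac n{n+1}T-2\eta-C_0(\log\Lambda+\kappa T+1).
$$
Letting $\eta\to0$ proves \eqref{eq-osc}.

\step{Step 2: Lelong numbers.}
Let $\phi\leq0$ be $\omega$-psh with $\phi\leq\nu\log|z|^2+O(1)$ in local coordinates. For small $\rho$, Yau's theorem gives $\psi$ as above with $\Lambda=O(\rho^{-2n})$ such that half of the mass of $\omega_\psi^n$ lies in $\{|z|\leq\rho\}$. Integration by parts gives
$$
\int\phi\,(\omega_\psi^n-\omega^n)=\sum_{j=0}^{n-1}\int\psi\,(\omega_\phi-\omega)\wedge\omega_\psi^j\wedge\omega^{n-1-j}\geq-nT .
$$
Hence $\nu\log(1/\rho)\leq nT+O(1)$. Using \eqref{eq-osc} and letting $\rho\to0$, we get $\nu\leq4n^2(n+1)C_0$.
\end{proof}

\subsection{Line bundles dominated by a class with small Lelong numbers}

In this subsection $(X,\Delta)$ is a klt pair with $X$ smooth of dimension $n$, and $\alpha$ and $M:=\alpha-(K_X+\Delta)$ are ample divisors. We will often use the obvious implication
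\begin{equation}\label{eq-mono}
0\preceq\xi\preceq C\alpha\quad\Longrightarrow\quad\lambda(\xi)\leq C\lambda(\alpha).
\end{equation}
The first lemma is a twisted form of Ou's generic nefness theorem \cite{Ou23}.

\begin{lemm}\label{lem-cot}
Every invertible subsheaf $L\subset\Omega_X^{\otimes p}$ satisfies $L\preceq p\alpha$.
\end{lemm}

\begin{proof}
By \cite{BDPP} and the additivity of maximal slopes under tensor products (see \cite{CP19}), it suffices to prove $\mu_{\gamma,\min}(T_X)\geq-\alpha\cdot\gamma$ for every movable curve class $\gamma$. Let $\mathcal F\subset T_X$ be the part of the Harder--Narasimhan filtration with positive slopes. We may assume $\mathcal F\neq T_X$. All slopes of $T_X/\mathcal F$ are non-positive, so
$$
\mu_{\gamma,\min}(T_X)\geq(K_{\mathcal F}-K_X)\cdot\gamma=(K_{\mathcal F}+\Delta+M)\cdot\gamma-\alpha\cdot\gamma .
$$
It remains to see that $K_{\mathcal F}+\Delta+M$ is pseudo-effective. This is clear if $\mathcal F=0$.

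Otherwise $\mathcal F$ is an algebraically integrable foliation by \cite{CP19}. It is induced by a fibration $\Gamma\to S$ on a resolution $\pi:\Gamma\to X$. Take for $M$ a general member, and let $B$ be the positive part of the crepant pull-back of $\Delta+M$. Then $K_\Gamma+B\succeq\pi^*\alpha$ is big on a general fiber. By the positivity theorem \cite[Theorem 3.4]{CP19}, for a suitable choice of $\Gamma\to S$ the divisor $K_{\Gamma/S}+B$ minus the ramification divisor is pseudo-effective up to $\pi$-exceptional divisors. Its push-forward is $K_{\mathcal F}+\Delta+M$.
\end{proof}

The second lemma is a quantitative form of an argument in \cite{DPS01,LP18}.

\begin{lemm}\label{lem-rigid}
For every $C$ there is $\lambda_1(n,C)>0$ with the following property. If $\chi(\sO_X)\neq0$ and $\lambda(\alpha)\leq\lambda_1$, then every line bundle $L$ with $0\preceq L\preceq C\alpha$ is torsion.
\end{lemm}

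\begin{proof}
Put $m_*:=n+(n+1)2^n+1$. If $\lambda_1$ is small, then by \eqref{eq-mono} and Skoda's lemma each $mL$ with $1\leq m\leq m_*$ has a semi-positive singular metric with trivial multiplier ideal. By the hard Lefschetz theorem of \cite{DPS01}, the space $H^0(X,\Omega_X^{n-q}\otimes mL)$ then surjects onto $H^q(X,K_X+mL)$.

The polynomial $\chi(K_X+mL)$ is non-zero at $m=0$, so it has at most $n$ roots. Hence, for some $p$, there are non-zero maps $\sO(-mL)\to\Omega^p_X$ for more than $2^n$ values of $m\leq m_*$. Choose a minimal set $m_0,\dots,m_k$ of such values whose images are generically linearly dependent. Then $k\geq1$, the images span a subsheaf $\mathcal G$ of rank $k$, and any $k$ of them are independent. Taking wedge products gives effective integral divisors
$$
D_j\sim\det\mathcal G+(m_0+\dots+m_k-m_j)L .
$$
By Lemma \ref{lem-cot} we have $D_j\preceq C'\alpha$ with $C'=C'(n,C)$. If $C'\lambda_1<1$, then $D_j=0$ by \eqref{eq-mono}. Thus $(m_0-m_1)L\sim0$.
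\end{proof}

\section{Bounded small modifications}\label{Sec4}

Throughout this section we work in the following setting.

\begin{set}\label{setting}
The integers $n$ and $r$ are fixed, and $(X,\Delta)$ is a sequence of pairs as in Theorem \ref{thm-pair}. We put $P:=-(K_X+\Delta)$. We are given ample divisors $\alpha$ such that $M:=P+\alpha$ is ample and $\lambda(\alpha)=o(1)$.
\end{set}

We argue by induction over rational images of $X$, keeping track of the divisors that come from $X$.

\begin{defi}
Let $g:X\dashrightarrow Z$ be a dominant rational map to a normal variety. A prime divisor over $Z$ is \emph{visible} if its valuation is proportional to the restriction of $\ord_D$ for a prime divisor $D\subset X$. We call $Z$ \emph{adapted} if every visible divisor lies on $Z$.
\end{defi}

Only finitely many prime divisors on $Z$ are invisible. If $Z$ is adapted and $\Q$-factorial, then $g^*$ is defined on Weil divisors and depends only on their visible part. It preserves integrality, effectivity, linear equivalence and pseudo-effectivity.

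\begin{prop}\label{prop-tower}
Let $g:X\dashrightarrow Z$ be dominant with $Z$ smooth and adapted, and let $I$ be the sum of the invisible prime divisors on $Z$. Let $(Z,B)$ be a $\delta$-lc pair such that $B$ is big and
$$
\delta I\preceq K_Z+B,\qquad g^*(K_Z+B)\preceq C\alpha .
$$
Then $Z$ is birational to a bounded $\Q$-factorial variety $Z'$ with the following properties, where $B'$ is the push-forward of $B$.
\begin{enumerate}
\item The prime divisors on $Z'$ are exactly the visible ones.
\item $(Z',B')$ is $\delta'$-lc for a constant $\delta'>0$.
\item $\deg(K_{Z'}+B')=o(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $\dim Z$, the case of a point being trivial. Write $B=\sum b_EE$.

\step{Step 1: a fibration.}
The line bundle $g^*K_Z$ injects into $\Omega_X^{\dim Z}$, so it is negative on a general very free rational curve. Thus neither $g^*K_Z$ nor $K_Z$ is pseudo-effective. Let $a\in(0,1]$ be the least number such that $K_Z+aB$ is pseudo-effective; it depends on $i$. By \cite{BCHM}, $a$ is rational and $(Z,aB)$ has a minimal model $(Z_1,aB_1)$ with a contraction $f:Z_1\to S$ such that
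$$
K_{Z_1}+aB_1\sim_\Q f^*\xi,\qquad\xi\text{ is ample},\qquad\dim S<\dim Z .
$$
Put $A_1:=A_{Z_1,aB_1}\geq\delta$. For a prime divisor $E\subset Z$ write $A_1(E)=1-ab_E+e_E$. Then $e_E\geq0$, with strict inequality exactly when $E$ is contracted on $Z_1$. The divisor $K_Z+aB$ is $\Q$-linearly equivalent to $\sum e_EE$ plus the trace of $f^*\xi$. Hence $g^*\sum e_EE\preceq C\alpha$, and \eqref{eq-mono} gives
\begin{equation}\label{eq-e}
e_E\leq C\lambda(\alpha)=o(1)\quad\text{for all visible }E .
\end{equation}

\step{Step 2: the base.}
If a prime divisor $E$ over $Z$ is vertical over $S$, we write the restriction of $\ord_E$ as $m_E\ord_{F(E)}$. The visible divisors over $S$ are the $F(E)$ with $E$ visible and vertical. The generalized pair on $S$ has log discrepancies
$$
\tilde A(F)=\min\{A_1(E)/m_E: F(E)=F\},
$$
and $\tilde A\geq\delta_1$ for a constant $\delta_1\in(0,1]$ by Theorem \ref{thm-birkar} (2). Put
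$$
n_F:=\begin{cases}\min\{e_E/m_E: E\text{ visible},\ F(E)=F\}&\text{if $F$ is visible},\\
\tilde A(F)-\delta_1/2&\text{otherwise}.\end{cases}
$$
For visible $F$ we have $n_F=o(1)$ by \eqref{eq-e}. We also have $\tilde A(F)\leq1+n_F$, as one sees by testing with an $E$ that attains $n_F$.

Take an adapted resolution $\tilde S\to S$ to which the nef moduli part $M_S$ descends. We may assume that the divisors with $\tilde A(F)\neq1$ or $n_F\neq0$ have simple normal crossings on $\tilde S$. Let $G_0$ be a sufficiently small ample divisor on $\tilde S$, and let $G$ be a general member of $M_S+G_0$. Define on $\tilde S$
$$
N_S:=\sum n_FF,\qquad B_S:=\sum(1-\tilde A(F))F+N_S+G .
$$
Then $B_S$ is effective and big, $(\tilde S,B_S)$ is $\delta_1/2$-lc, and $K_{\tilde S}+B_S\sim_\Q\xi_{\tilde S}+N_S+G_0$. Every invisible divisor has coefficient at least $\delta_1/2$ in $N_S$. By the definition of $n_F$, the pull-back of $\xi_{\tilde S}+N_S$ to $X$ is $\preceq g^*(K_Z+aB)$. The pull-back of $G_0$ is $\preceq\alpha$.

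So the induction hypothesis applies and gives a bounded $S'$ with a $\delta_2$-lc pair $(S',B_S')$, where we may assume $\delta_2\leq\delta$. Let $L$ be the trace of $\xi_{\tilde S}+N_S$ on $S'$. It is $\Q$-linearly equivalent to an effective divisor of degree $o(1)$.

On a high model of $S$, write the pull-back of $L$ minus the pull-back of $\xi$ as $\sum w_FF$. Then $w_F=n_F$ for visible $F$. The crepant pull-back of $B'_S$ is the sum of $\sum(1-\tilde A(F)+w_F)F$, the pull-back of $G$, and the difference of the pull-backs of $(G_0)_{S'}$ and $G_0$. The last two terms are effective. Therefore
\begin{equation}\label{eq-base}
\tilde A(F)-w_F\geq\delta_2\quad\text{for all }F .
\end{equation}

\step{Step 3: a bounded model over $S'$.}
Take a high log resolution $W$ of $Z$ and $Z_1$ with a morphism $h:W\to S'$. Define $B^*$ on $W$ as the crepant pull-back of $aB_1$, plus $h^*L$, minus the pull-back of $\xi$. Then $K_W+B^*\sim_\Q h^*L$. The log discrepancy of $E$ for $(W,B^*)$ is $A_1(E)$ if $E$ is horizontal, and $A_1(E)-m_Ew_{F(E)}$ if $E$ is vertical. By \eqref{eq-base} it is always at least $\delta_2$.

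Let $\mathcal I$ be the set of invisible prime divisors on $W$ that are not horizontal divisors of $Z_1$. Every prime divisor $E\notin\mathcal I$ on $W$ lies on $Z$. Its coefficient in $B^*$ is $ab_E-d_E$, where
$$
d_E:=e_E\ \text{ if $E$ is horizontal},\qquad d_E:=e_E-m_En_{F(E)}\ \text{ if $E$ is vertical}.
$$
We have $0\leq d_E\leq C\lambda(\alpha)$.

Define a klt boundary $B^\natural$ on $W$ as follows. It has coefficient $ab_E$ at $E\notin\mathcal I$. At $E\in\mathcal I$ it has a coefficient in $(0,1)$ larger than that of $B^*$. Then $R:=B^\natural-B^*$ is effective and has two further properties:
\begin{itemize}
\item Its horizontal components are the horizontal divisors that are exceptional over $Z_1$.
\item Every prime divisor of $S'$ is dominated by a prime divisor that is not contained in $R$, namely one with $d_E=0$.
\end{itemize}
On the generic fiber of $h$, the support of $B^\natural$ contains that of the pull-back of $B$. So $B^\natural$ is big over $S'$.

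By \cite{BCHM}, a minimal model program over $S'$ for $K_W+B^\natural\sim_\Q h^*L+R$ ends with a $\Q$-factorial model $h:Z^\flat\to S'$. It contracts only components of $R$. By the negativity lemma on the generic fiber, it contracts all the horizontal ones. What remains of $R$ is very exceptional and nef over $S'$, hence zero by \cite[Lemma 3.3]{Bir12}.

Thus $B^*$ and $B^\natural$ have the same push-forward $B^\flat$ on $Z^\flat$. The pair $(Z^\flat,B^\flat)$ is crepant to $(W,B^*)$, so it is $\delta_2$-lc. By Lemma \ref{lem-bdd} (1) and Theorem \ref{thm-birkar} (3), the morphism $Z^\flat\to S'$ is bounded. In particular $\deg B^\flat\leq C$.

\step{Step 4: recovering the visible divisors.}
By Theorem \ref{thm-birkar} (1), the pair $(Z^\flat,(1+t)B^\flat)$ is $\delta_2/2$-lc for a rational constant $t>0$. A visible divisor $E$ that is missing on $Z^\flat$ satisfies $A_{Z^\flat,B^\flat}(E)\leq1+o(1)$. We claim that $A_{Z^\flat,(1+t)B^\flat}(E)\leq1$.

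This is clear if $A_{Z^\flat}(E)\leq1$. Otherwise $A_{Z^\flat}(E)\geq1+1/l$, where $l$ is the bounded Cartier index of $K_{Z^\flat}$. Then $\ord_E(B^\flat)\geq1/l-o(1)$, and the claim follows.

So there is a $\Q$-factorial $Z'\to Z^\flat$ extracting exactly the missing visible divisors. It is bounded by Theorem \ref{thm-birkar} (3). The variety $Z'$ is adapted, all its prime divisors lie on $Z$, and
$$
K_{Z'}+aB'\sim_\Q h^*L+\sum d_EE ,
$$
where the sum runs over the extracted divisors. The right hand side is $\Q$-linearly equivalent to an effective divisor of degree $o(1)$. Since $aB'\geq0$, parts (1), (3) and (4) of Lemma \ref{lem-bdd} show that $-K_{Z'}$ is pseudo-effective.

\step{Step 5: the threshold $a$ tends to one.}
Consider the identity
$$
a(K_{Z'}+B')=(K_{Z'}+aB')+(1-a)(-K_{Z'}).
$$
Pulling it back to $X$ gives $0\preceq(1-a)(-g^*K_Z)\preceq C\alpha$. If $\lim a<1$, then $g^*K_Z$ is torsion by Lemma \ref{lem-rigid}, because $\chi(\sO_X)=1$. This contradicts Step 1. Hence $a\to1$, and the identity gives (3).

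The push-forward of $\delta I$ is $\preceq K_{Z'}+B'$, so it is zero. This gives (1). Finally, $B'$ exceeds the crepant pull-back of $B^\flat$ by an effective divisor of degree $o(1)$. That divisor is at most the pull-back of an effective divisor of degree $o(1)$ on $Z^\flat$, since $Z'\to Z^\flat$ is bounded and birational. Now (2) follows from Theorem \ref{thm-birkar} (1).
\end{proof}

\section{Descent of almost nef divisors}\label{Sec5}

This section is independent of Setting \ref{setting}. Its aim is the following extension of the descent theorem of \cite{Bir21b}.

\begin{prop}\label{prop-descent}
Let $Y_0$ be a bounded variety of dimension $d$, and let $\Gamma\to Y_0$ be an arbitrary sequence of resolutions. Let $P$ be a Cartier divisor on $\Gamma$, and let $\alpha$ be a divisor such that $\alpha$ and $M:=P+\alpha$ are semi-ample. Assume that
$$
M\cdot H^{d-1}\leq C,\qquad\alpha\cdot H^{d-1}=o(1).
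$$
Then there is a bounded resolution $Y\to Y_0$ such that $P$ and $P_Y$ have the same pull-back to a common resolution. Moreover $P_Y$ is linearly equivalent to a bounded divisor that is nef over $\KK$.
\end{prop}

As in \cite{Bir21b}, we combine bounded crepant extractions with an ascending chain condition. The known chain conditions do not apply to $M$, whose denominators are unbounded, or to $P$, which need not be nef. We prove the one that we need by induction on $d$.

\subsection{Multiplicities}

Since $M$ and $\alpha$ are nef, the degree conditions hold on every bounded birational model $V$. If $V$ is smooth, then $CH\pm P_V$ are nef by Lemma \ref{lem-bdd} (1). Hence $K_V+P_V+C'H$ is effective of bounded degree for some $C'$. So the class of $P_V$ is bounded, and by push-forward this holds for every normal $V$.

If $M_V$ and $\alpha_V$ are $\Q$-Cartier, let $m_V(v)\geq0$ be the order along $v$ of the pull-back of $M_V$ minus that of $M$. This is the order along $v$ of the base ideal of the linear system on $V$ induced by $|kM|$, divided by $k$. Define $a_V(v)\geq0$ and $\rho_V(v)$ in the same way from $\alpha$ and $P$. Thus $\rho_V=m_V-a_V$, and we want $V$ with $\rho_V\equiv0$.

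If $V$ is klt, Theorem \ref{thm-birkar} (1) and Lemma \ref{lem-bdd} (4) give
\begin{equation}\label{eq-mult}
m_V\leq CA_V,\qquad a_V\leq o(1)A_V,\qquad l\rho_V(E)\in\mathbb Z
\end{equation}
for all prime divisors $E$ over $V$ and a constant $l$. In particular, for a bounded $E$ the number $\rho_V(E)$ is independent of $i$ and equals $\lim m_V(E)\geq0$.

\begin{lemm}\label{lem-integral}
Let $V$ be smooth and let $y\in V$ be a point, not necessarily closed. If $m_V(\ord_y)<1$ and $a_V(\ord_y)<1$, then $\rho_V(v)=0$ for every divisorial $v$ whose center contains $y$.
\end{lemm}

\begin{proof}
By semi-continuity we may assume that $y$ is the generic point of the center. The integer $\rho_V(\ord_y)$ has absolute value less than one, so it is zero. Blow up $y$. The order of the weak transform of an ideal at a point over $y$ is at most the order of the ideal at $y$. So the hypotheses hold at the new center of $v$. By Zariski's lemma, $v$ appears after finitely many such blow-ups.
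\end{proof}

\subsection{Proof of Proposition \ref{prop-descent}}

We use induction on $d$, the case $d\leq1$ being clear. By a \emph{model} we mean a bounded birational morphism $V\to Y_0$ with $V$ klt and $\Q$-factorial. In pairs, $M$ stands for a general member. Put
$$
t_i(V):=\inf_v\frac{A_V(v)}{m_V(v)},\qquad t(V):=\lim t_i(V)\in(0,\infty].
$$

\step{Step 1: reduction to two claims.}
Suppose that $t(V)=\infty$, and let $Y\to V$ be a bounded resolution. For all $y\in Y$ we have
$$
m_Y(\ord_y)\leq m_V(\ord_y)\leq A_V(\ord_y)/t_i(V)=o(1).
$$
Thus $\rho_Y\equiv0$ by Lemma \ref{lem-integral}. By Lemma \ref{lem-bdd} (1), $M_Y+o(1)H$ and $o(1)H-\alpha_Y$ are nef. So $P_Y$ is nef over $\KK$, and we are done. It therefore suffices to prove:
\begin{enumerate}
\item[(A)] The finite values $t(V)$ contain no infinite strictly increasing sequence.
\item[(B)] If $t(V)<\infty$, there is a model $V'$ with $t(V')>t(V)$.
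\end{enumerate}

Fix $V$ with $t:=t(V)<\infty$. For rational $c>t$, the ideal $\J(V,cM_V)$ is non-trivial, and it is bounded by Lemma \ref{lem-bdd} (2). As $c$ decreases to $t$, its zero set over $\KK$ stabilizes to a non-empty set $Z$ of codimension at least two. Fix such a $c$, and a constant $N$ with $I_Z^N\subset\J(V,cM_V)$. Then
\begin{equation}\label{eq-loj}
c\,m_V(v)\leq A_V(v)+N\,v(I_Z)\quad\text{for all }v .
\end{equation}

Let $Z_0$ be a component of $Z$. Cut $V$ by $\dim Z_0$ hyperplanes, general for each $i$. We obtain a bounded klt variety $V^\circ$ and a point $y\in Z_0\cap V^\circ$ that is isolated in $Z\cap V^\circ$. We restrict all data to $V^\circ$ and write $A,m,a,\rho$ for the resulting functions. The relations \eqref{eq-mult}, \eqref{eq-loj} and $t_i(V)\,m\leq A$ remain true.

\step{Step 2: there is a bounded divisor $E$ over $y$ with $A(E)=t\rho(E)$.}
We use the truncation argument of C.~Xu \cite{Xu20}. The lc threshold $u_i$ of $M_{V^\circ}$ at $y$ tends to $t$, and at this threshold $y$ is an isolated non-klt point. By tie-breaking (see \cite{LX20}), $u_i$ is computed by the valuation $v_i$ of a plt blow-up of $y$. By \eqref{eq-loj},
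$$
N\,v_i(\mathfrak m_y)\geq(c/u_i-1)A(v_i)\geq\delta A(v_i).
$$
Theorem \ref{thm-birkar} (4) gives a constant $l$, which we take to be a multiple of the index of $K_{V^\circ}$, and a function $\phi$ near $y$ such that $\frac1l\operatorname{div}\phi$ is lc and $v_i(\phi)=lA(v_i)$. Fix $k\geq lN/\delta$. The ideal $\mathfrak b:=(\phi)+\mathfrak m_y^k$ is bounded, $(V^\circ,\mathfrak b^{1/l})$ is lc, and $v_i$ is one of its lc places.

Take a bounded log resolution $V^\sharp$ of $(V^\circ,\mathfrak b)$. Then $v_i$ is monomial at a stratum formed by lc places of $\mathfrak b^{1/l}$, and the stratum is the same for almost all $i$. Let $\sigma=\mathbb R_{\geq0}^s$ be the corresponding cone of monomial valuations. On $\sigma$, the function $A$ is a fixed rational linear form. The functions $m$ and $a$ are concave and piecewise linear, and $a\to0$ locally uniformly.

The functions $m$ converge locally uniformly to a continuous function $m_\infty$. Indeed, $m-m_{V^\sharp}$ is linear with bounded coefficients. For each fixed $q$ the ideal $\J_q:=\J(V^\sharp,qM_{V^\sharp})$ is bounded, and
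$$
w(\J_q)\leq q\,m_{V^\sharp}(w)\leq w(\J_q)+A_{V^\sharp}(w)\quad\text{for }w\in\sigma,
$$
where the first inequality comes from subadditivity.

It follows that $A-tm_\infty\geq0$ on $\sigma$, with equality at $w_\infty:=\lim v_i/A(v_i)$. Let $\sigma_0$ be the face containing $w_\infty$ in its relative interior. Near $w_\infty$ in $\sigma_0$, the bounded concave functions $m$ and $a$ are uniformly Lipschitz. By \eqref{eq-mult}, the linear pieces of $\rho=m-a$ have coefficients with bounded denominators. So there are only finitely many possibilities for $\rho$ near $w_\infty$ (compare \cite{KT09}).

Hence, near $w_\infty$ in $\sigma_0$, the function $m_\infty$ equals $\rho$ for almost all $i$ and is rational piecewise linear. The non-negative function $A-tm_\infty$ vanishes on the smallest cell of linearity containing $w_\infty$. A rational point of this cell gives $E$. In particular $t$ is rational and $\rho(E)>0$.

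\step{Step 3: proof of \textup{(A)}.}
As $E$ is an lc place of $\mathfrak b^{1/l}$, there is a bounded birational morphism $V^+\to V^\circ$ with exceptional locus $E$, such that $-E$ is relatively ample and $(V^+,E)$ is lc. The divisor $P_{V^+}$ is the pull-back of $P_{V^\circ}$ minus $\rho(E)E$, so it is ample on $E$. By Step 2, $K_{V^+}+E+tP_{V^+}$ is a pull-back from $V^\circ$.

We apply the induction hypothesis to the restrictions of $P$, $\alpha$ and $M$ to the strict transform of $E$ on a high resolution. The degree conditions are inherited because $E$ is bounded. We obtain a bounded resolution $U\to V^+$, with smooth strict transform $E_U$ of $E$, such that the restriction of $P$ descends to a line bundle $Q$ on $E_U$ that is nef over $\KK$.

We can arrange that $P_U|_{E_U}\sim Q$. To see this, write $P_U|_{E_U}\sim Q+D_M-D_\alpha$, where $D_M$ and $D_\alpha$ are the fixed parts of the restricted linear systems. They are effective, of degree $O(1)$ and $o(1)$ respectively, and $D:=D_M-D_\alpha$ is integral. So $D$ is effective and bounded. After further blow-ups we may assume that its components are smooth. If $F$ is a component, then $\rho_U(\ord_F)\geq1$ by Lemma \ref{lem-integral}. Blowing up $F$ leaves $E_U$ unchanged and replaces $D$ by $D-\rho_U(\ord_F)F$. After finitely many steps $D=0$. This persists on higher bounded models, since $D$ can only decrease and remains effective. So we may also assume that $U$ is a log resolution.

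Write the pull-back of $K_{V^+}+E+tP_{V^+}$ as $K_U+E_U+B_U+tP_U$. The coefficient of $E'$ in $B_U$ is $1-A(E')+t\rho(E')\leq1$. Restricting to $E_U$ and pushing forward to the normalization $E^\nu$, we get a generalized lc pair over $\KK$ with
$$
K_{E^\nu}+B_E+tQ\equiv0,\qquad B_E=\operatorname{Diff}_{E^\nu}(0)+t\sum\mu_FF .
$$
Here $\sum\mu_FF$ comes from restricting $\sum\rho_{V^+}(E')E'$, so $\mu_F\geq0$. As $P_{V^+}$ is ample on $E$, either $Q\not\equiv0$ or some $\mu_F>0$.

If $\mu_F>0$, then $(V^+,E)$ is plt at the generic point of $F$. There the different has coefficient $(k-1)/k$ and $kP_{V^+}$ is Cartier, for some $k\in\mathbb Z_+$. So every coefficient of $B_E$ is $1$ or $(k-1+jt)/k$ with an integer $j\geq0$, and the second form holds with $j\geq1$ when $\mu_F>0$.

If $t$ runs through a strictly increasing sequence, these coefficients and $t$ form a set with the descending chain condition. By Theorem \ref{thm-acc}, either $t$ or some $(k-1+jt)/k\leq1$ with $j\geq1$ lies in a fixed finite set. Since $j\leq1/t$ is bounded, this leaves finitely many values of $t$. This proves (A).

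\step{Step 4: proof of \textup{(B)}.}
Fix a rational $t'<t$ close to $t$. Then $(V,t'M_V)$ is $\delta$-lc for some $\delta>0$. By Step 2, $(V^\circ,t'M_{V^\circ})$ has a divisor of log discrepancy at most $1/2$ over $y$. As the hyperplanes are general, $(V,t'M_V)$ has such a divisor with center $Z_0$: blow up the corresponding stratum of a log resolution.

Let $V'\to V$ be a $\Q$-factorial model extracting one such divisor for each component $Z_0$ of $Z$. It is bounded by Theorem \ref{thm-birkar} (3). Let $G$ be its reduced exceptional divisor. For every $c'\geq t'$, the crepant pull-back of $c'M_V$ contains $G/2$. Hence
\begin{equation}\label{eq-gain}
A_{V'}(v)-c'm_{V'}(v)\geq A_V(v)-c'm_V(v)+v(G)/2 .
\end{equation}
Since $V$ is $\Q$-factorial, $G$ contains the preimage of $Z$. So $v(I_Z)\leq N'v(G)$ for a constant $N'\geq1$.

Put $\theta:=1/(2NN')$ and $c':=\theta c+(1-\theta)t_i(V)$. Add $\theta$ times \eqref{eq-loj} to $1-\theta$ times the inequality $t_i(V)m_V\leq A_V$. This shows that the right hand side of \eqref{eq-gain} is non-negative. Therefore $t(V')\geq\theta c+(1-\theta)t>t$. \qed

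\section{Proofs of the main results}\label{Sec6}

\subsection{Nefness in bounded sequences}

\begin{prop}\label{prop-open}
Let $(V,\Delta)$ be a bounded klt pair. If $-(K_V+\Delta)$ is nef over $\KK$, then it is nef on $V_i$ for almost all $i$.
\end{prop}

\begin{proof}
Let $L$ be a fixed positive Cartier multiple of $-(K_V+\Delta)$, and put $n:=\dim V$. Suppose that $L$ is not nef on $V_i$. Then $L+\tau H$ is nef but not ample for some real numbers $0<\tau=o(1)$. Call a closed subset of a variety finite over $V_i$ \emph{critical} if $L+\tau H$ is not ample on it. A set is critical if and only if one of its components is, and the property is invariant under finite surjective maps.

We prove the following claim by induction on $\dim W$. Applied to $(V,\Delta)$, it gives a contradiction.

\smallskip
\noindent\textit{Claim. Let $W$ be a normal variety with a bounded finite morphism to $V$. Let $B$ be any sequence of effective divisors such that $K_W+B$ is $\Q$-Cartier and $K_W+B\equiv sL+u\tau H$ with $|s|,|u|\leq C$. If $W$ is critical, then so is $\Nklt(W,B)$.}
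\smallskip

A point is never critical, so let $\dim W>0$. By Lemma \ref{lem-bdd} (3), $L$ is pseudo-effective on $W_i$. Choose a rational $\tau'\in(0,\tau/2)$ and an effective $\Q$-Cartier divisor $D\equiv L+\tau'H$ on $W_i$.

Let $R$ be an extremal ray of $\overline{NE}(W_i)$ on which $L+\tau H$ vanishes. Then $L$ is negative on $R$. For $c\geq0$, the class $K_W+B+cD$ equals $(s-u+c-c\tau'/\tau)L$ on $R$. For a large constant $c$ this coefficient exceeds $2n$. So every curve in $R$ has $(K_W+B+cD)$-degree less than $-2n$.

By the cone theorem for arbitrary pairs \cite[Theorem 1.1]{Fuj11}, a negative extremal ray either contains a curve of degree at least $-2n$, or comes from the non-lc locus. Hence $\Nlc(W,B+cD)$ is critical.

Now let $c\geq0$ be the least number such that $\Nklt(W,B+cD)$ is critical. It is rational and bounded above. We must show that $c=0$. If $c>0$, then $\Nlc(W,B+cD)$ is not critical, because it lies in $\Nklt(W,B+c'D)$ for some $c'<c$. So some lc center is critical. Let $T$ be minimal among the critical lc centers. By Lemma \ref{lem-bdd} (2), $T$ and its normalization $T^\nu$ are bounded.

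By adjunction \cite[Theorem 1.1]{FH}, the restriction of $K_W+B+cD$ to $T^\nu$ is the log canonical divisor of a generalized pair with effective boundary. Its non-klt locus maps into the union of $\Nlc(W,B+cD)$ and the lc centers that do not contain $T$. Outside the non-lc locus, an intersection of lc centers is a union of lc centers \cite[Theorem 9.1]{Fuj11}. By the minimality of $T$, this non-klt locus is not critical.

The nef part plus $\tau'H$ is nef and big. We can therefore absorb it into the boundary without changing the non-klt locus. This gives $B_T\geq0$ with
$$
K_{T^\nu}+B_T\equiv(s+c)L+(u\tau+(c+1)\tau')H
$$
such that $\Nklt(T^\nu,B_T)$ is not critical. As $T^\nu$ is critical, this contradicts the induction hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{thm-pair}}\label{sub-pair}

We prove the following more precise statement.

\begin{theo}\label{thm-seq}
In Setting \ref{setting}, the divisor $P=-(K_X+\Delta)$ is nef for almost all $i$. Moreover $(X,\Delta)$ is crepant birational to a bounded sub-pair $(Y,\Delta_Y)$ with $Y$ smooth.
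\end{theo}

\begin{proof}
The pair $(X,\Delta)$ is $1/r$-lc. Apply Proposition \ref{prop-tower} with $Z=X$ and $B=\Delta+M$, where $M$ is a general member. We get a bounded $\Q$-factorial variety $X'$, isomorphic to $X$ in codimension one, such that $\deg\alpha_{X'}=o(1)$. Consequently $M_{X'}$ and the strict transform $\Delta'$ of $\Delta$ have bounded degree. As $r\Delta'$ is integral, $\Delta'$ is bounded.

Apply Proposition \ref{prop-descent} to the pull-backs of $rP$ and $r\alpha$ to a common resolution of $X$ and $X'$. We get a bounded resolution $Y\to X'$ to which $P$ descends, and $P_Y$ is nef over $\KK$. Write $P_Y=-(K_Y+\Delta_Y)$. Then $(Y,\Delta_Y)$ is crepant birational to $(X,\Delta)$, so it is sub-klt. The divisor $\Delta_Y$ has bounded support, bounded degree, and coefficients in $\frac1r\mathbb Z$ that are less than one. Hence it is bounded.

Over $\KK$, consider the generalized pair on $X'$ with boundary $\Delta'$ and nef part $(1+u)P_Y$. For $u=0$ its crepant boundary on $Y$ is $\Delta_Y$. So it is generalized klt for a small rational $u>0$. Its log canonical divisor is $uP_{X'}$, which is pseudo-effective. Also $X'$ is $\Q$-factorial over $\KK$ by Lemma \ref{lem-bdd} (4).

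By Theorem \ref{thm-mm} there is a minimal model $X'\dashrightarrow X''$ over $\KK$. The pair $(X'',\Delta'')$ is klt, and $P'':=-(K_{X''}+\Delta'')$ is nef over $\KK$. By Proposition \ref{prop-open}, $P''$ is nef on $X''_i$.

It remains to compare the pull-backs $\overline P$ and $\overline{P''}$ on a common resolution. The divisor $P_Y$ is nef over $\KK$ and has trace $P''$ on $X''$. So the negativity lemma over $\KK$ gives $\overline P\leq\overline{P''}$.

On the other hand, $\overline P-\overline{P''}$ has effective push-forward to $X_i$. Indeed, $X'\dashrightarrow X''$ is $P_{X'}$-negative, and $X$ and $X'$ have the same prime divisors. Moreover $\overline{P''}-\overline P$ is nef over $X_i$. So the negativity lemma over $X_i$ gives $\overline P\geq\overline{P''}$.

Thus $\overline P=\overline{P''}$, and $P$ is nef.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pair}]
If the theorem fails, there is a sequence of counterexamples with $\lambda(\alpha)\to0$. Replace $\alpha$ by a rational class $\alpha'$ such that $\alpha'-\alpha$ and $2\alpha-\alpha'$ are ample. Then $\lambda(\alpha')\leq2\lambda(\alpha)$, and we are in Setting \ref{setting}. This contradicts Theorem \ref{thm-seq}.
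\end{proof}

\subsection{Proof of Theorem \ref{thm-ricci}}

\begin{proof}[Proof of Theorem \ref{thm-ricci}]
Rescale so that $\diam(X,\omega)=1$, and let $\Ric(\omega)\geq-\varepsilon\omega$ with $0<\varepsilon\leq\kappa(n)$. Since $H^{2,0}(X)=0$, the class $\alpha:=\varepsilon[\omega]/2\pi$ is a real ample class. The class $-K_X+\alpha$ is nef, and $\lambda(\alpha)\leq C(n)\varepsilon$ by Proposition \ref{prop-lelong}. For small $\varepsilon$, Theorem \ref{thm-pair} shows that $-K_X$ is nef.

Suppose that the Betti numbers are unbounded for every choice of $\varepsilon$. Then we obtain a sequence in Setting \ref{setting}, with $\Delta=0$, whose total Betti numbers tend to infinity. By the change of variables formula of motivic integration \cite{Bat99}, the Hodge polynomial of $X$ is the stringy $E$-function of the sub-pair $(Y,\Delta_Y)$ in Theorem \ref{thm-seq}. As this sub-pair is bounded, its $E$-function is the same for almost all $i$. This is a contradiction.
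\end{proof}

The following example shows that the conclusion of Theorem \ref{thm-ricci} cannot be strengthened to the existence of a K\"ahler metric with $\Ric\geq0$.

\begin{ex}\label{ex}
Let $X_0$ be the blow-up of $\mathbb P^2$ at the nine base points of a general pencil of cubics, and let $D$ be a nodal member. By Yau's theorem, $X_0$ has a K\"ahler metric with $\Ric\geq0$. Move one of the nine points along $D$. The metric extends smoothly to the resulting family $X_s$. So, for any given $\varepsilon$, the surfaces $X_s$ satisfy $\Ric\cdot\diam^2\geq-\varepsilon$ for small $s$.

The normal bundle of the strict transform of $D$ is a non-constant holomorphic function of $s$ with values in $\operatorname{Pic}^0(D)\cong\mathbb C^*$. When it lies off the unit circle, $-K_{X_s}$ is not hermitian semi-positive. This phenomenon was found by Koike; see the classification in \cite{CFSTZ}.
\end{ex}

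\begin{rem}\label{rem-general}
(1) Theorem \ref{thm-ricci} also applies to every compact K\"ahler manifold with $H_1(X,\mathbb Z)=0$ and $h^{p,0}(X)=0$ for all $p>0$. Indeed, such a manifold is projective with $\chi(\sO_X)=1$. Suppose that the base of its maximally rationally connected fibration has dimension $q>0$. By \cite{GHS03,BDPP} there is a pseudo-effective invertible subsheaf of $\Omega_X^q$. For small $\varepsilon$ it is torsion by Lemmas \ref{lem-cot} and \ref{lem-rigid}, hence trivial. This contradicts $h^{q,0}(X)=0$.

(2) Problem \ref{prob} remains open in general. One test case is $X=\mathbb P(E)$ over a Calabi--Yau manifold, where $c_1(E)=0$ and $E$ is nef up to a class with small Lelong numbers. One would have to show that $E$ is numerically flat. Our method uses bounded models of $X$, and these are not available there.
\end{rem}

\end{document}
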